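\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
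\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{On the Transcendental Brauer--Manin Obstruction over Extensions of Divisible Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an everywhere locally soluble smooth projective variety over a number field $k$ whose geometric Picard group is torsion-free, for example a K3 surface. We show that there is an integer $N$ such that $X$ has no Brauer--Manin obstruction over any extension of $k$ of degree divisible by $N$. No linear disjointness is required, and no finiteness of the Brauer group is assumed. The main tool is a formula, in terms of global $2$-forms, for the values of Brauer classes on a $p$-adic polydisc, which holds over all finite extensions at once. We also show that the theorem fails for a threefold with fundamental group of order $2$.
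\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a nice (smooth, projective and geometrically integral) variety over a number field $k$, and suppose that $X(\A_k)\neq\emptyset$. A Brauer--Manin obstruction on $X$ disappears over some finite extensions $L/k$ and may persist over others. Viray \cite[\S4]{Vir} asks what can be said about the set of $L$ with $X(\A_L)^{\Br}\neq\emptyset$, and in particular for conditions on $L$ that force the obstruction to vanish.

That divisibility of $[L:k]$ should be such a condition is an idea of Kanevsky \cite{Kan}. Creutz and Viray \cite[Corollary 3.4]{CV} prove vanishing for extensions of suitable degree when $\Pic(\Xb)$ is torsion-free, $\Br(\Xb)=0$, and $L$ is linearly disjoint from a fixed field. Disjointness has been removed for certain rationally connected varieties: by Roven and Wang \cite{RW} for conic bundles with four geometric singular fibers, and by Biswas, C-Ramachandran and Samanta \cite{BCS} for some normic bundles, mostly for Galois $L/k$.

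In all of these cases the groups $\Br(X_L)/\Br(L)$ have bounded order. For a K3 surface they are unbounded, so enlarging $L$ to kill one obstruction may always create another. Linear disjointness is the usual way to keep new classes out, as in \cite{Ier}. We show that a condition on the degree alone is enough.

\begin{Theorem}\label{thm:main}
Let $X$ be a nice variety over a number field $k$ such that $\Pic(\Xb)$ is torsion-free and $X(\A_k)\neq\emptyset$. Then there is an integer $N\geq1$ such that for every finite extension $L/k$,
\[
N\mid[L:k]\quad\Longrightarrow\quad X(\A_L)^{\Br(X_L)}\neq\emptyset .
\]
\end{Theorem}

The condition on $\Pic(\Xb)$ holds for all geometrically simply connected varieties, including K3 surfaces, hyperk\"ahler varieties, smooth surfaces in $\PP^3$, and rationally connected varieties. Skorobogatov \cite{Sko} conjectures that the Brauer--Manin obstruction is the only one on K3 surfaces. Under this conjecture, Theorem \ref{thm:main} gives a locally soluble K3 surface a point over every extension of degree divisible by $N$, and so over a cyclotomic extension.

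The new classes are controlled by the following local result. It makes no assumption on the reduction of $X$, and it is uniform in the extension $F$. Put $M_p=H^2(\Xb,\Q_p/\Z_p(1))$, and let $V_p$ denote the rational Tate module.

\begin{Theorem}\label{thm:local}
Let $X$ be a nice variety over a finite extension $K$ of $\Q_p$ with $\Pic(\Xb)$ torsion-free, and let $x\in X(K)$. There is a $G_K$-stable subgroup $M^\flat\subseteq M_p$ with the following properties.
\begin{enumerate}[label=$(\roman*)$]
\item $V_pM^\flat$ is the kernel of the Hodge--Tate map $H^2(\Xb,\Q_p(1))\to H^0(X,\Omega^2)\otimes_K\Cp(-1)$.
\item Let $F/K$ be any finite extension, and let $\lambda$ be a character of $M_p^{G_F}/(M^\flat)^{G_F}$. Then there is a point $y\in X(F)$ such that
\[
\inv_F\big(\alpha(y)-\alpha(x)\big)=\lambda(\bar\alpha)\quad\text{for all }\alpha\in H^2(X_F,\Q/\Z(1)),
\]
where $\bar\alpha$ is the image in $M_p$ of the $p$-primary part of $\alpha$.
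\end{enumerate}
\end{Theorem}

The link between $2$-forms and values of wild Brauer classes is due to Bright and Newton \cite{BN}, who work with good reduction and Kato's refined Swan conductor. It was developed further by Ambrosi, Newton and Pagano \cite{ANP}. Our evaluation formula (Theorem \ref{thm:formula}) is in the spirit of Kurihara's explicit reciprocity law \cite{Kur}, and is deduced from the pro-\'etale cohomology of the open polydisc.

The proof of Theorem \ref{thm:main} has two parts. We begin with a point of $X(\A_k)$ and regard it as a point of $X(\A_L)$, as in \cite[\S3]{CV} and \cite[Theorem 3.1]{RW}. It then pairs with $\Br(X_L)$ through corestriction. We show that corestriction becomes highly divisible on the classes that lie in $M^\flat$ at every place above $p$, because their Galois representation has a perfect Lie algebra. For the other classes this can fail, and we cancel their contribution by using Theorem \ref{thm:local} to move the point at the places above $p$.

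The hypothesis on $\Pic(\Xb)$ cannot be weakened to finiteness of the fundamental group.

\begin{Theorem}\label{thm:example}
There are a number field $k$ and a nice threefold $X/k$ with $\pi_1(\Xb)\cong\Z/2\Z$ and $X(\A_k)\neq\emptyset$ such that for every $N\geq1$, some extension $L/k$ of degree $N$ has $X(\A_L)^{\Br(X_L)}=\emptyset$.
\end{Theorem}

\section{Preliminaries}

\subsection{Notation}
We write $G_F$ for the absolute Galois group of a field $F$. A $p$-adic field is a finite extension of $\Q_p$ inside $\Cp$. The valuation $v$ on $\Cp$ has $v(p)=1$, and its valuation ring is $\oo$. We write $\chi$ for the $p$-adic cyclotomic character, $\rec$ for the local reciprocity map, and $\kappa(u)\in H^1(-,\Z_p(1))$ for the Kummer class of $u$. Compact groups carry their Haar probability measure $\mu$, and $\mathbf e(t)=e^{2\pi it}$ for $t\in\Q/\Z$.

\subsection{The Brauer--Manin pairing}
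Let $X$ be a nice variety over a number field or a $p$-adic field $F$, with $\Pic(\Xb)$ torsion-free. Then $H^1(\Xb,A)=0$ for every finite abelian group $A$, and $H^0(X,\Omega^1)=0$. Put
\[
M=H^2(\Xb,\Q/\Z(1))=\bigoplus_pM_p .
\]
Each $M_p$ is cofinitely generated. Since $H^3(F,\Q/\Z(1))=H^3(F,\mathbb G_m)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\[
\Br(F)\to H^2(X,\Q/\Z(1))\to M^{G_F}\to0 .
\]
The middle group surjects onto $\Br(X)$. For $m\in M^{G_F}$, let $\alpha_m$ denote any lift.

If $F$ is $p$-adic and $x,y\in X(F)$, put $\theta_{x,y}(m)=\inv_F(\alpha_m(y)-\alpha_m(x))$. If $F$ is a number field and $x\in X(\A_F)$, put $\theta_x(m)=\sum_w\inv_w\alpha_m(x_w)$. These are well-defined characters of $M^{G_F}$, and an adelic point $x$ lies in the Brauer--Manin set if and only if $\theta_x=0$.

Let $L/k$ be an extension of number fields, and let $x_L\in X(\A_L)$ be the image of $x\in X(\A_k)$. Corestriction commutes with evaluation and preserves local invariants (see \cite[Lemma 3.1]{CV}), so
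\begin{equation}\label{eq:norm}
\theta_{x_L}=\theta_x\circ\Nm_{L/k},\qquad \Nm_{L/k}\colon M^{G_L}\to M^{G_k}.
\end{equation}

\subsection{Norms in $p$-adic Lie extensions}

\begin{Lemma}\label{lem:norm}
Let $k$ be a number field and let $A$ be a cofinitely generated $p$-primary $G_k$-module. Suppose that the Lie algebra $\fg$ of the image $G$ of $G_k$ in $\Aut(A)$ satisfies $\fg=[\fg,\fg]$. Then for every $e\geq0$ there is an $n$ such that
\[
p^n\mid[L:k]\quad\Longrightarrow\quad\Nm_{L/k}(A^{G_L})\subseteq p^e(A^{G_k}).
\]
\end{Lemma}

\begin{proof}
Suppose that the inclusion fails for fields $L_j$ with $p^j\mid[L_j:k]$, and let $H_j\subseteq G$ be the image of $G_{L_j}$. Write $[L_j:k]=a_j[G:H_j]$. Then $\Nm_{L_j/k}=a_j\Nm_{G/H_j}$, so $p^e\nmid a_j$, and $[G:H_j]\to\infty$.

Choose a decreasing basis $(P_i)$ of open normal pro-$p$ subgroups of $G$. After passing to a subsequence, $G_i=H_jP_i$ is independent of $j\geq i$. Put $H=\bigcap G_i$, so that $G_i=HP_i$. The group $H$ is not open. Otherwise its Frattini subgroup would be open, and we would have $H_j=H$ for large $j$. Hence its Lie algebra $\fh$ is a proper subalgebra of $\fg$. As $H_j\subseteq G_i$ for $j\geq i$, we obtain a contradiction once we show that
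\begin{equation}\label{eq:goal}
\Nm_{G/G_i}(A^{G_i})\subseteq p^e(A^G)\quad\text{for some }i.
\end{equation}

Suppose first that $\fh$ has codimension $1$. We claim that a nonzero vector $u\in V_pA$ killed by $\fh$ is killed by $\fg$. Choose $\xi\in\fg\setminus\fh$, and write $[h,\xi]\equiv\rho(h)\xi\bmod\fh$ for $h\in\fh$. By induction, $h\xi^iu\equiv i\rho(h)\xi^iu$ modulo the span of $u,\dots,\xi^{i-1}u$. So the $\xi^iu$ span a $\fg$-module, of dimension $t$ say, on which $h$ has trace $\binom t2\rho(h)$. All traces vanish since $\fg$ is perfect. If $t\geq2$, then $\rho=0$ and $\fh$ is an ideal of codimension $1$, which is impossible. So $t=1$ and $\xi u=0$, proving the claim.

It follows that the divisible part of $A^H$, and hence all of $A^H$, is fixed by an open subgroup. Thus $A^{G_i}=A^H$ for all $i\geq i_0$. On this group $\Nm_{G_{i_0}/G_i}$ is multiplication by $[G_{i_0}:G_i]$, a power of $p$ that tends to infinity. This gives \eqref{eq:goal}.

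Now suppose that $\fh$ has codimension at least $2$. We claim that for each finite $p$-primary $G$-module $B$,
\begin{equation}\label{eq:lim}
\varprojlim_{\Cor}H^q(G_i,B)=0\qquad(q=0,1).
\end{equation}
Choose an open normal uniform subgroup $P\subseteq G$ acting trivially on $B$. We have $H^q(G_i,B)=H^q(G,\Ind_{G_i}^GB)$, and all the cohomology groups involved are finite. By the Hochschild--Serre spectral sequence for $P$ and Mackey's formula, it suffices to show that $\varprojlim H^q(P\cap gG_ig^{-1},\Z/p\Z)=0$ for $g\in G$ and $q\leq 1$. By Poincar\'e duality \cite{Laz}, this limit is dual to $H^{\dim G-q}(P\cap gHg^{-1},\Z/p\Z)$. That group vanishes, because $P\cap gHg^{-1}$ is torsion-free and so has cohomological dimension $\dim H\leq\dim G-2$.

By \eqref{eq:lim} and finiteness, there are $i\leq i'$ such that the corestrictions
\[
H^1(G_i,A[p^e])\to H^1(G,A[p^e])\quad\text{and}\quad(A/p^eA)^{G_{i'}}\to(A/p^eA)^{G_i}
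\]
are zero. By the second, the norm maps $A^{G_{i'}}$ into $(p^eA)^{G_i}$. By the first, the norm maps $(p^eA)^{G_i}$ into the kernel of $(p^eA)^G\to H^1(G,A[p^e])$, which is $p^e(A^G)$.
\end{proof}

\subsection{A pairing with differentials}
Let $\mathbb U$ be the group of sequences $(u_n)_{n\geq0}$ in $\oo^\times$ with $u_{n+1}^p=u_n$ and $u_0\in1+p^2\oo$. The map $(u_n)\mapsto p^{-2}\log u_0$ gives an exact sequence
\begin{equation}\label{eq:log}
0\to\Z_p(1)\to\mathbb U\to\oo\to0 .
\end{equation}
Let $F$ be a $p$-adic field. Tensoring \eqref{eq:log} with $\Q_p/\Z_p$ gives a connecting map
\[
t_F\colon H^1(F,\Cp/\oo)\to H^2(F,\Q_p/\Z_p(1))=\Q_p/\Z_p ,
\]
which is compatible with corestriction. The boundary of $a\in\OO_F$ in \eqref{eq:log} is $\kappa(\exp p^2a)$. By local class field theory,
\begin{equation}\label{eq:cft}
t_F(a\psi)=\pm\psi(\rec(\exp p^2a))\qquad\big(a\in\OO_F,\ \psi\in H^1(F,\Q_p/\Z_p)\big).
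\end{equation}

Define $\partial\colon\OO_F\to H^1(F,\oo(1))$ by $\partial a=pa\,\kappa(a)$ and $\partial0=0$. This is a $\Z_p$-derivation. Indeed, by Fontaine \cite{Fon}, the module $\Omega^1_{\overline{\Z}_p/\Z_p}$ is divisible with Tate module $(\zeta_p-1)^{-1}\oo(1)$, where $\Z_p(1)$ is embedded by $d\log$. If $(a_n)$ is a compatible system of $p^n$-th roots of $a$, then $((a/a_n)\,da_n)$ is a compatible system of $p^n$-division points of $da$. So the boundary of $da$ is $a\kappa(a)$.

Put $\Omega_F=\Omega^1_{\OO_F/\Z_p}$. This is a finite $\OO_F$-module, generated by $d\varpi$ for any uniformizer $\varpi$. Applying $\partial$ to $\exp p^2a$ shows that
\begin{equation}\label{eq:kummer}
\kappa(\exp p^3a)=p^2\partial a\quad\text{in }H^1(F,\oo(1)).
\end{equation}
We define a pairing
\[
\langle\ ,\ \rangle_F\colon(\Cp/\oo)(-1)^{G_F}\times\Omega_F\to\Q_p/\Z_p,\qquad\langle\gamma,b\,da\rangle_F=t_F(\gamma\cup b\,\partial a).
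\]
It is biadditive, and $\langle b\gamma,\xi\rangle_F=\langle\gamma,b\xi\rangle_F$ for $b\in\OO_F$. The constants in the next lemma do not depend on $F$.

\begin{Lemma}\label{lem:pairing}
Let $\gamma\in(\Cp/\oo)(-1)^{G_F}$ have order $p^n$.
\begin{enumerate}[label=$(\roman*)$]
\item We have $p^n\leq p^3[F:\Q_p]$.
\item If $\langle\gamma,\Omega_F\rangle_F=0$, then $n\leq7$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $n\geq3$. Fix a generator $\varepsilon$ of $\Z_p(1)$, and write $\gamma=p^{-n}b\otimes\varepsilon^{-1}$ with $b\in\overline{\Q}_p$ and $0\leq v(b)<1$. For $g\in G_F$ we have $g(b)/b\in\chi(g)(1+p^{n-1}\oo)$, so
\[
\log\chi(g)\equiv(g-1)\log b\pmod{p^{n-1}\oo},
\]
where $\log p=0$. Thus $p^{1-n}\log\chi\in H^1(F,\Q_p/\Z_p)$ dies in $H^1(F,\Cp/\oo)$. On units we have $\chi\circ\rec=\Nm_{F/\Q_p}^{\pm1}$, so \eqref{eq:cft} gives $\Tr_{F/\Q_p}(\OO_F)\subseteq p^{n-3}\Z_p$. Taking the trace of $1$ proves $(i)$.

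It also follows that $\Nm_{F/\Q_p}(1+p^2\OO_F)\subseteq1+p^{n-1}\Z_p$. So $F'=F(\mu_{p^{n-1}})$ has conductor dividing $p^2$ over $F$. By the conductor--discriminant formula its different divides $p^2$, and therefore $p^2\Omega_{F'}\subseteq\OO_{F'}\,d\OO_F$. For $a\in\OO_F$ and $a'\in\OO_{F'}$, the projection formula gives
\[
\langle\gamma,a'\,da\rangle_{F'}=\langle\gamma,\Tr_{F'/F}(a')\,da\rangle_F .
\]
Under the hypothesis of $(ii)$ we conclude that $\langle p^2\gamma,\Omega_{F'}\rangle_{F'}=0$.

Suppose that $s=n-3\geq5$. We have $v(gb-b)\geq n-1$ for $g\in G_{F'}$. By Ax's theorem \cite{Ax}, there is $b'\in F'$ with $v(b-b')\geq n-1-p/(p-1)^2\geq s$. Then $0\leq v(b')<1$ and $p^3\gamma=p^{-s}b'\otimes\varepsilon^{-1}$. Let $\varpi$ be a uniformizer of $F'$, and let $\psi=p^{-s}\varepsilon^{-1}\cup\kappa(\varpi)$ be the Kummer character of $\varpi^{1/p^s}$. By \eqref{eq:cft},
\[
0=\langle p^3\gamma,a\,d\varpi\rangle_{F'}=\pm\psi(\rec(\exp p^3b'\varpi a))\qquad(a\in\OO_{F'}).
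\]
Hence $\psi\circ\rec$ kills $1+p^5\OO_{F'}$. On the other hand, the unramified extension of $F'$ of degree $p$ is generated by the $p$-th root of some $w\in1+p\OO_{F'}$. The Hilbert symbol of order $p$ of $w$ and $\varpi$ is nontrivial, so $\psi(\rec w)$ has order $p^s$. Since $w^{p^4}\in1+p^5\OO_{F'}$, this contradicts $s\geq5$.
\end{proof}

\subsection{The cohomology of a polydisc}
Let $K$ be a $p$-adic field. Cohomology of rigid spaces is pro-\'etale cohomology, and $\Oh$ is the completed structure sheaf \cite{Sch}. The sequence \eqref{eq:log} has an evident sheaf version, with $\Oh^+$ in place of $\oo$. We collect the results from $p$-adic Hodge theory that we need.

\begin{Theorem}\label{thm:hodge}\leavevmode
\begin{enumerate}[label=$(\roman*)$]
\item If $U/K$ is a smooth affinoid or an open polydisc, then $H^q(U_{\Cp},\Oh(q))=\Omega^q(U_{\Cp})$. This identification is functorial and multiplicative, and it sends $\kappa(u)$ to $du/u$.
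\item If $X/K$ is nice, then $V=H^2(\Xb,\Q_p(1))$ is de Rham, and
\[
V\otimes\Cp=H^2(X_{\Cp},\Oh(1))=\bigoplus_{q=0}^2H^{2-q}(X,\Omega^q)\otimes_K\Cp(1-q).
\]
The projection to the summand $q=2$, which is the Hodge--Tate map, is given locally by $(i)$.
\item If $B/K$ is an open polydisc and $q\geq1$, then $H^q(B_{\Cp},\Q_p(q))\to\Omega^q(B_{\Cp})$ is a topological isomorphism onto the closed forms.
\end{enumerate}
\end{Theorem}

For $(i)$ and $(ii)$, see \cite{Sch} and \cite[\S3]{Sch2}. Part $(iii)$ is due to Colmez--Nizio\l{} \cite{CN} and Le Bras \cite{LB}. See also \cite[Theorem 7.7]{Bos2}, and \cite[\S3]{EGN} for the compatibility with the Hodge--Tate map. These computations hold for the condensed cohomology groups \cite{Bos1,Bos2}, so there are Hochschild--Serre spectral sequences in continuous Galois cohomology for the spaces in $(i)$ and $(iii)$.

By Tate \cite{Tat}, if $E$ is a Banach space over $K$, then $H^i(K,E\widehat\otimes\Cp(j))$ is $E$ when $j=0$ and $i\leq1$, and is zero otherwise. Hence for a smooth affinoid $U/K$ we have, functorially in $U$,
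\begin{equation}\label{eq:tate}
H^2(U,\Oh(2))=\Omega^2(U),\qquad H^2(U,\Oh(1))=\Omega^1(U),\qquad H^2(U,\Oh)=0 .
\end{equation}

\begin{Corollary}\label{cor:inj}
Let $B/K$ be an open polydisc and let $W$ be a $p$-adic representation of $G_K$. A class in $H^2(B,W)$ that vanishes both at the origin and in $H^2(B,W\otimes\Oh)$ is zero.
\end{Corollary}

\begin{proof}
Compare the Hochschild--Serre spectral sequences for $W$ and $W\otimes\Oh$. By Theorem \ref{thm:hodge}$(iii)$, the map is injective on $E_2^{0,2}$. It is also injective on $E_2^{1,1}$, because radial integration gives a continuous $G_K$-equivariant retraction of $\Omega^1(B_{\Cp})$ onto the closed forms. As $E_\infty^{1,1}\subseteq E_2^{1,1}$ in both sequences, the class comes from $H^2(K,W)$. It vanishes at the origin, so it is zero.
\end{proof}

\section{Proofs of main theorems}

Until the end of the proof of Theorem \ref{thm:local}, let $X/K$ and $x$ be as in that theorem. Put $d=\dim X$ and $g=\dim H^0(X,\Omega^2)$. For a form $\eta=\sum f_i\,dz_i$ with $f_i\in\OO_K\langle z_1,\dots,z_d\rangle$ and a point $y\in\OO_F^d$, put $y^*\eta=\sum f_i(y)\,dy_i\in\Omega_F$.

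\begin{Theorem}\label{thm:formula}
There are a closed unit polydisc $D\subseteq X^{\mathrm{an}}$ with origin $x$, one-forms $\eta_1,\dots,\eta_g$ with coefficients in $\OO_K\langle z\rangle$, and a $G_K$-homomorphism
\[
c=(c_1,\dots,c_g)\colon M_p\to(\Cp/\oo)(-1)^g
\]
with the following properties. The forms $d\eta_j$ are linearly independent over $K$, and $V_p(\ker c)$ is the kernel of the Hodge--Tate map. For every finite extension $F/K$ and every $y\in D(F)=\OO_F^d$, the character $\theta_{x,y}$ kills the prime-to-$p$ part of $M^{G_F}$, and
\begin{equation}\label{eq:formula}
\theta_{x,y}(m)=\sum_{j=1}^g\langle c_j(m),y^*\eta_j\rangle_F\qquad(m\in M_p^{G_F}).
\end{equation}
\end{Theorem}

\begin{proof}
We first construct a universal class. Put $T=\Hom(M_p,\Q_p/\Z_p)$, so that $T[1/p]=V^*$ with $V=H^2(\Xb,\Q_p(1))$. The vanishing of $H^1$ gives $H^2(\Xb,A(1))=\Hom(T,A)$ for finite abelian $p$-groups $A$. If $A$ is a $G_K$-module, the classes in $H^2(X,A(1))$ that vanish at $x$ therefore form the group $\Hom_{G_K}(T,A)$. Taking $A=T/p^nT$ and passing to the limit gives a class $\mathbf u\in H^2(X,T(1))$ that vanishes at $x$. An element $m\in M_p^{G_F}$ is a $G_F$-homomorphism $T\to\Q_p/\Z_p$, and
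\begin{equation}\label{eq:universal}
\theta_{x,y}(m)=\inv_F(m_*y^*\mathbf u).
\end{equation}

Put $W=V^*(1)$. Then $W\otimes\Oh$ is a sum of copies of $\Oh$, $\Oh(1)$ and $\Oh(2)$. By \eqref{eq:tate}, the image of $\mathbf u$ in $H^2(U,W\otimes\Oh)$ is a tuple of $1$-forms and $2$-forms on each affinoid open $U\subseteq X^{\mathrm{an}}$. These glue to global forms, so the $1$-forms vanish. The image of $\mathbf u$ is thus
\[
\sum_{j=1}^gc_j\,\omega_j,\qquad c_j\in(V^*\otimes\Cp(-1))^{G_K},
\]
where $\omega_1,\dots,\omega_g$ is a basis of $H^0(X,\Omega^2)$. By Theorem \ref{thm:hodge}$(ii)$, the $c_j$ are the coordinates of the Hodge--Tate map. Choose a torsion-free submodule $\Lambda=p^aT$ of $T$, and rescale the basis so that $c_j\in\Lambda\otimes\oo(-1)$. Pairing with $M_p$ then defines $c$, and $V_p(\ker c)$ is as claimed.

Next we write down a second class with the same image. The $\omega_j$ are closed. Choose coordinates $z$ at $x$, scaled so that the unit polydisc $D$ lies in $X^{\mathrm{an}}$ and
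\[
\omega_j=p^5d\eta_j,\qquad\eta_j=\sum_if_{ji}\,dz_i,\qquad f_{ji}\in\OO_K\langle z\rangle .
\]
Let $\delta$ be the connecting map of the sheaf version of \eqref{eq:log}, tensored with $\Lambda(-1)$. Put
\[
\mathbf u'=\sum_{j,i}\delta(c_jf_{ji})\cup\kappa(\exp p^3z_i)\in H^2(D,\Lambda(1)).
\]
This class vanishes at the origin.

To find its image, let $\delta'$ denote the connecting map of
\[
0\to\Oh(1)\to\mathbb B_{\mathrm{dR}}^+/\mathrm{Fil}^2\to\Oh\to0
\]
and of its twists by representations. The map $u\mapsto\log[u]$ sends \eqref{eq:log} to this sequence, inducing the inclusion on the left and $p^2$ on the right. So $\delta$ becomes $p^2\delta'$ after extending coefficients to $\Oh$. Since $V^*(-1)$ is de Rham, $c_j$ lifts to an invariant of $V^*(-1)\otimes B_{\mathrm{dR}}^+$. Multiplication by this lift shows that $\delta'(c_jf)=c_j\delta'(f)$. Thus $\delta(c_jf)$ has image $c_j\,\kappa(\exp p^2f)$. By Theorem \ref{thm:hodge}$(i)$, the image of $\mathbf u'$ in $H^2(D,W\otimes\Oh)$ is
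\[
\sum_{j,i}p^5c_j\,df_{ji}\wedge dz_i=\sum_jc_j\,\omega_j .
\]

By Corollary \ref{cor:inj}, $\mathbf u-\mathbf u'$ vanishes with coefficients in $W$ on the open unit polydisc. With coefficients in $T(1)$, it is therefore killed by some $p^b$ on a smaller closed polydisc. There it is the boundary of a class in $H^1$ with coefficients in $T(1)\otimes^{\mathbf L}\Z/p^b\Z$, which we may choose to vanish at $x$. A class with finite coefficients that vanishes at $x$ vanishes on a neighborhood of $x$ \cite[\S4.2]{Ber}. So $\mathbf u=\mathbf u'$ on a still smaller polydisc.

For a point $y$ of this polydisc, \eqref{eq:universal} and \eqref{eq:kummer} give
\[
\theta_{x,y}(m)=\sum_{j,i}t_F\big(c_j(m)f_{ji}(y)\cup\kappa(\exp p^3y_i)\big)=\sum_j\langle c_j(m),y^*(p^2\eta_j)\rangle_F .
\]
Replace $\eta_j$ by $p^2\eta_j$, and rescale the coordinates so that this polydisc becomes $D$. This proves \eqref{eq:formula}. Finally, an open polydisc over $\Cp$ has no higher cohomology with finite coefficients of order prime to $p$ \cite[\S7.4]{Ber}. Hence classes of order prime to $p$ are constant on $D(F)$.
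\end{proof}

Fix the data of Theorem \ref{thm:formula}. For a finite extension $F/K$, put
\[
r=[F:\Q_p],\qquad Q=c(M_p^{G_F}),\qquad b=\dim_{\mathbb F_p}M_p[p].
\]
Every $\theta_{x,y}$ with $y\in\OO_F^d$ is a character of $Q$. The group $Q$ is a subquotient of $M_p$, so Lemma \ref{lem:pairing}$(i)$ gives
\begin{equation}\label{eq:size}
|Q|\leq(p^3r)^b,\qquad|Q[p^n]|\leq p^{nb}.
\end{equation}

\begin{Lemma}\label{lem:bias}
There are constants $n_1,C,\sigma>0$, independent of $F$, such that
\[
\Big|\int_{\OO_F^d}\mathbf e(\theta_{x,y}(\gamma))\,d\mu(y)\Big|\leq Cp^{-\sigma r}\qquad\text{for all }\gamma\in Q\setminus Q[p^{n_1}].
\]
\end{Lemma}

\begin{proof}
Let $\gamma=(\gamma_j)$ have order $p^n$. Put $s=\lceil n/3\rceil$ and $\phi(y)=\sum_j\langle\gamma_j,y^*\eta_j\rangle_F$. Fix $y$, and consider $\phi(y+p^sh)$ for $h\in\OO_F^d$. In its Taylor expansion the terms of order at least $3$ vanish. So
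\[
\beta(h,h')=\phi(y+p^s(h+h'))-\phi(y+p^sh)-\phi(y+p^sh')+\phi(y)
\]
is symmetric and biadditive. Explicitly, with $\eta_j=\sum f_{ji}\,dz_i$,
\[
\beta(h,h')=\sum_j\Big\langle p^{2s}\gamma_j,\ \sum_{i,l}\frac{\partial f_{ji}}{\partial z_l}(y)(h_l\,dh_i'+h_l'\,dh_i)+\sum_{i,l,l'}\frac{\partial^2f_{ji}}{\partial z_l\partial z_{l'}}(y)h_lh'_{l'}\,dy_i\Big\rangle_F .
\]
Let $\varpi$ be a uniformizer of $F$. The Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\beta(h,\varpi h')-\beta(\varpi h,h')=\langle p^{2s}\omega_y(h,h'),d\varpi\rangle_F,\qquad\omega_y(h,h')=\sum_j(d\eta_j)_y(h,h')\,\gamma_j .
\end{equation}

Let $R\subseteq\OO_F^d$ be the radical of $\beta$. Suppose that $h$ and $\varpi h$ lie in $R$. Applying \eqref{eq:leibniz} to all multiples of $h'$ shows that $p^{2s}\omega_y(h,h')$ is orthogonal to $\Omega_F$. By Lemma \ref{lem:pairing}$(ii)$, $h$ lies in the $\OO_F$-module
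\[
R'=\{h: p^{2s+7}\omega_y(h,\cdot)=0\}.
\]
It follows that $[\OO_F^d:R]^2\geq[\OO_F^d:R']$. Call $y$ \emph{good} if $p^{2s+8}\omega_y\neq0$. In that case $\OO_F^d/R'$ is not killed by $p$, so it has at least $p^r$ elements. Weyl differencing now gives
\begin{equation}\label{eq:weyl}
\Big|\int_{\OO_F^d}\mathbf e(\phi(y+p^sh))\,d\mu(h)\Big|^2\leq\mu(R)\leq p^{-r/2}\qquad\text{for good }y.
\end{equation}

It remains to bound the measure of the other points. Choose a generator of $\Z_p(1)$, and lift $\gamma_j$ to $b_j\in\Cp$. Then $\min v(b_j)<1-n$. The $d\eta_j$ are linearly independent over $\Cp$, so some coefficient of $\sum b_j\,d\eta_j$ has Gauss valuation at most $a-n$, where $a$ depends only on the $\eta_j$. Rescale this coefficient to a series $f$ of Gauss valuation $0$. If $y$ is not good, then $v(f(y))\geq n-a-2s-8$. We choose $n_1$ so that this is at least $1$ for $n>n_1$.

The series $f$ lies in a fixed finite-dimensional subspace of $\Cp\langle z\rangle$. So it is congruent modulo $p$ to a polynomial of degree at most a fixed $B\geq1$. Now, if the value at $t\in\OO_F$ of a one-variable polynomial of degree at most $B$ has valuation exceeding the Gauss valuation by at least $1/d$, then $v(t-\tau)\geq1/(dB)$ for some root $\tau$. Such $t$ have measure at most $Bp^{-r/(dB)}$. Applying this to one variable at a time gives
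\[
\mu\{y:v(f(y))\geq1\}\leq dB\,p^{-r/(dB)}.
\]
The lemma follows by averaging the integral in \eqref{eq:weyl} over $y$.
\end{proof}

The next lemma is a form of Warning's second theorem.

\begin{Lemma}\label{lem:warning}
There is a constant $\nu>0$, independent of $F$, such that the set of $y\in\OO_F^d$ for which $\theta_{x,y}$ kills $Q[p^{n_1}]$ has measure at least $\nu$.
\end{Lemma}

\begin{proof}
Let $\Theta(y)$ be the restriction of $\theta_{x,y}$ to $Q[p^{n_1}]$. It lies in a group of order at most $p^{n_1b}$ that is killed by $p^{n_1}$. Reduce the $\eta_j$ modulo $p^{n_1}$ in \eqref{eq:formula}. This shows that $\Theta$ is a sum of multiadditive functions of between $1$ and $B'$ arguments, evaluated on the diagonal, where $B'$ is independent of $F$. So for any $y_1,\dots,y_J$ there are elements $\Theta_I$ such that
\[
\Theta\Big(\sum_{i\in S}y_i\Big)=\sum_{I\subseteq S,\ 1\leq|I|\leq B'}\Theta_I\qquad\text{for all }S\subseteq\{1,\dots,J\}.
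\]
By Ramsey's theorem, if $J$ is large in terms of $p$, $n_1$, $b$ and $B'$, there is a set $S$ of size $B'!\,p^{n_1}$ on which $\Theta_I$ depends only on $|I|$. The numbers $\binom{|S|}{i}$ with $1\leq i\leq B'$ are divisible by $p^{n_1}$, so the sum vanishes for this $S$. If the $y_i$ are independent and uniformly distributed, then each nonempty subset sum is uniformly distributed. Hence we may take $\nu=2^{-J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\lambda$ be a character of $Q/Q[p^{n_1}]$. Orthogonality of characters gives
\[
|Q|\cdot\mu\{y:\theta_{x,y}=\lambda\}=\sum_{\gamma\in Q}\mathbf e(-\lambda(\gamma))\int\mathbf e(\theta_{x,y}(\gamma))\,d\mu(y).
\]
By Lemma \ref{lem:warning}, the terms with $\gamma\in Q[p^{n_1}]$ contribute at least $\nu$. By Lemma \ref{lem:bias} and \eqref{eq:size}, the others contribute at most $C(p^3r)^bp^{-\sigma r}$ in absolute value. So there is an $r_0$, independent of $F$, such that for $r\geq r_0$ every such $\lambda$ equals some $\theta_{x,y}$.

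Choose $n_2\geq n_1$ with $p^{n_2}\geq p^3r_0$, and put $M^\flat=\ker(p^{n_2}c)$. Then $V_pM^\flat=V_p(\ker c)$, which gives $(i)$. We have just proved $(ii)$ when $r\geq r_0$. If $r<r_0$, then $M_p^{G_F}\subseteq M^\flat$ by Lemma \ref{lem:pairing}$(i)$, and we take $y=x$.
\end{proof}

We now turn to number fields. Let $X/k$ be as in Theorem \ref{thm:main}, and fix $x=(x_v)\in X(\A_k)$. The next lemma is immediate when $\Br(X)/\Br(k)$ is known to be finite.

\begin{Lemma}\label{lem:finite}
The character $\theta_x$ has finite order.
\end{Lemma}

\begin{proof}
Choose a finite extension $k'/k$ and a point $y\in X(k')$. By \eqref{eq:norm}, the restriction of $\theta_{x_{k'}}$ to $M^{G_k}$ is $[k':k]\theta_x$, so we may assume that $k'=k$. By reciprocity, $2\theta_x=-2\sum_v\theta_{x_v,y}$, where $v$ runs over the finite places. Since $\Pic(\Xb)$ is torsion-free, there is a finite set of places outside which every class in $\Br(X)$ has constant evaluation \cite[Theorem D]{BN}. It therefore suffices to show that each $\theta_{x_v,y}$ has finite order.

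By Theorem \ref{thm:formula} and Lemma \ref{lem:pairing}$(i)$, we have $\theta_{x_v,x'}=0$ for all $x'\in X(k_v)$ close to $x_v$. Choose a nice curve in $X_{k_v}$ through $x_v$ and $y$, with Jacobian $J$. The classes $[x'-x_v]$, for points $x'$ of the curve close to $x_v$, generate an open subgroup of the compact group $J(k_v)$. Evaluation of Brauer classes on degree zero cycles of the curve factors through $J(k_v)$, so the index of this subgroup kills $\theta_{x_v,y}$.
\end{proof}

Fix a prime $p$. For each place $v\mid p$, fix an embedding $\iota_v\colon\bar k\to\Cp$ inducing $v$, and let $M_v^\flat\subseteq M_p$ be the subgroup that Theorem \ref{thm:local} attaches to $x_v$. Define the $G_k$-module
\[
A_p=\bigcap_{v\mid p}\ \bigcap_{\tau\in G_k}\tau M_v^\flat .
\]

\begin{Lemma}\label{lem:perfect}
The image of $G_k$ in $\Aut(A_p)$ has a perfect Lie algebra.
\end{Lemma}

\begin{proof}
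The representation $V_0=V_pA_p\subseteq H^2(\Xb,\Q_p(1))$ is killed by the Hodge--Tate map at each $v\mid p$. So as a $G_{k_v}$-module, $V_0\otimes\Cp$ is a sum of copies of $\Cp$ and of, say, $a_v$ copies of $\Cp(1)$. The character $\det\Ind_{G_k}^{G_\Q}V_0$ is therefore $\chi^a$ times a character of finite order, where $a=\sum_v[k_v:\Q_p]a_v$. By the Weil conjectures, $V_0$ is pure of weight $0$. Hence $a=0$, and every $a_v$ is zero.

By Sen's theorem \cite{Sen}, a Hodge--Tate representation with all weights zero has finite inertia. The map $\Aut(A_p)\to\mathrm{GL}(V_0)$ has finite kernel, so the inertia groups above $p$ have finite image in $\Aut(A_p)$. If the Lie algebra were not perfect, an open subgroup of the image of $G_k$ would surject onto $\Z_p$. The resulting $\Z_p$-extension of a number field would be unramified above $p$, and hence everywhere. This contradicts the finiteness of the class group.
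\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:finite}, $\theta_x$ has finite order $\prod_{p\in S}p^{e_p}$. For $p\in S$, Lemmas \ref{lem:perfect} and \ref{lem:norm} give an integer $n_p$ for the module $A_p$ and the exponent $e_p$. Put $N=\prod_{p\in S}p^{n_p}$, and let $L/k$ have degree divisible by $N$. By \eqref{eq:norm}, the character $\theta_{x_L}$ kills $M_p^{G_L}$ for $p\notin S$, and it kills $A_p^{G_L}$ for $p\in S$.

Let $p\in S$. For each place $w$ of $L$ above a place $v\mid p$, choose $\tau_w\in G_k$ such that $\iota_v\tau_w$ induces $w$. Localization at $w$ is the map $m\mapsto\tau_wm$. For fixed $v$, the $\tau_w$ represent the double cosets $G_{k_v}\backslash G_k/G_L$, and $M_v^\flat$ is stable under $G_{k_v}$. Hence localization gives an injection
\[
M_p^{G_L}/A_p^{G_L}\hookrightarrow\bigoplus_{v\mid p}\bigoplus_{w\mid v}M_p^{G_{L_w}}/(M_v^\flat)^{G_{L_w}} .
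\]
Extend the character $-\theta_{x_L}$ of the left side to a character $(\lambda_w)$ of the right side. By Theorem \ref{thm:local}, there are points $y_w\in X(L_w)$ such that $\theta_{x_v,y_w}$ equals $\lambda_w$ on the $p$-primary part and vanishes on the prime-to-$p$ part.

Do this for every $p\in S$, and put $y_w=x_v$ at all other places. The resulting point $y\in X(\A_L)$ satisfies
\[
\theta_y=\theta_{x_L}+\sum_{p\in S}\sum_{v\mid p}\sum_{w\mid v}\theta_{x_v,y_w}=0,
\]
so $y\in X(\A_L)^{\Br(X_L)}$.
\end{proof}

\begin{Remark}
If $H^0(X,\Omega^2)=0$, then $A_p=M_p$ and the point $x_L$ itself lies in the Brauer--Manin set. In general, Lemma \ref{lem:norm} cannot be applied to all of $M_p$. Its conclusion fails for $\Q_p/\Z_p(\psi)$, with $p$ odd and $\psi\colon G_k\to1+p\Z_p$ nontrivial, since the norms in the tower cut out by $\psi$ are surjective. Such modules occur for K3 surfaces with complex multiplication. Note also that Lemma \ref{lem:norm} is proved by compactness, so we obtain no explicit value of $N$.
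\end{Remark}

\section{Torsion in the Picard group}

A double cover of $X$ gives Brauer classes whose corestrictions need not become divisible. If the cover is \'etale, these classes are also constant on small polydiscs, so both parts of the argument above break down. The following example makes this precise.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Since $5^4\equiv1\pmod8$, the matrices in $\SL_4(\Z)$ congruent to $5I$ modulo $8$ form a nonempty coset of a congruence subgroup, which is Zariski dense in $\SL_4$. Choose such a matrix $(a_{ij})$ all of whose minors are nonzero, and put $q_i(x)=\sum_ja_{ij}x_j^2$. The equations
\[
y_i^2=q_i(x_1,x_2,x_3,x_4)\qquad(1\leq i\leq4)
\]
define a smooth complete intersection threefold $Y\subseteq\PP^7_\Q$, which is geometrically simply connected. The involution $(x,y)\mapsto(x,-y)$ acts freely on $Y$. Let $X$ be the quotient, and let $\tau\in H^1(X,\mu_2)$ be the class of $Y\to X$. Then $\pi_1(\Xb)\cong\Z/2\Z$. At a point of $X(F)$ above $x\in\PP^3(F)$, the value of $\tau$ is the square class of any nonzero $q_i(x)$. Conversely, $x$ lifts to $X(F)$ if the $q_i(x)$ are nonzero and lie in one square class.

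Put $k_n=\Q(\zeta_{2^n})$ for $n\geq2$. We first show that $X(\A_{k_n})\neq\emptyset$ for large $n$. The point $x=(1,1,1,1)$ lifts to $X(\Q_2)$, and $X(\Q_p)\neq\emptyset$ for almost all $p$. Let $p$ be one of the remaining odd primes. Each $q_i$ is nonzero modulo $p$, so over some unramified extension of $\Q_p$ of $2$-power degree there is an $x$ for which all $q_i(x)$ are units. They become squares in its unramified quadratic extension, which is contained in the completions of $k_n$ for large $n$. Fix $n_0$ with $X(\A_{k_{n_0}})\neq\emptyset$, and put $k=k_{n_0}$.

Write $N=2^aN'$ with $N'$ odd, put $n=n_0+a$, and let $L$ be any extension of $k_n$ of degree $N'$. Then $[L:k]=N$. Consider
\[
\alpha=\tau\cup(1-\zeta_{2^n})\in\Br(X_L).
\]
The field $L$ has no real places. At a finite place $w$, represent the image in $\PP^3$ of a local point by a primitive integral vector $x$. If $w\nmid2$, then some $q_i(x)$ is a unit, because $\det(a_{ij})=1$. As $1-\zeta_{2^n}$ is also a unit, the invariant of $\alpha$ is $0$. If $w\mid2$, choose $i$ such that $x_i$ is a unit. Then $q_i(x)\equiv5x_i^2\pmod8$, so $\tau$ takes the value $5$. At the unique place of $k_n$ above $2$, the element $1-\zeta_{2^n}$ is a uniformizer and $\sqrt5$ generates the unramified quadratic extension. So $(5,1-\zeta_{2^n})$ has invariant $1/2$ there. For every point of $X(\A_L)$, the invariants of $\alpha$ therefore sum to $N'/2\neq0$ in $\Q/\Z$.
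\end{proof}

\begin{thebibliography}{ANP25}

\bibitem[ANP25]{ANP} E. Ambrosi, R. Newton and M. Pagano, \emph{Wild Brauer classes via prismatic cohomology}, arXiv:2509.22025.

\bibitem[Ax70]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Ber93]{Ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993), 5--161.

\bibitem[BCS26]{BCS} M. Biswas, D. C-Ramachandran and B. Samanta, \emph{On the vanishing of the Brauer--Manin obstruction for normic bundles}, arXiv:2607.25287.

\bibitem[Bos21]{Bos1} G. Bosco, \emph{On the $p$-adic pro-\'etale cohomology of Drinfeld symmetric spaces}, arXiv:2110.10683.

\bibitem[Bos23]{Bos2} G. Bosco, \emph{Rational $p$-adic Hodge theory for rigid-analytic varieties}, arXiv:2306.06100.

\bibitem[BN23]{BN} M. Bright and R. Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. \textbf{234} (2023), 819--891.

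\bibitem[CN20]{CN} P. Colmez and W. Nizio\l, \emph{On the cohomology of the affine space}, in $p$-adic Hodge Theory, Simons Symposia, Springer, 2020.

\bibitem[CV23]{CV} B. Creutz and B. Viray, \emph{Quadratic points on intersections of two quadrics}, Algebra Number Theory \textbf{17} (2023), 1411--1452.

\bibitem[EGN24]{EGN} V. Ertl, S. Gilles and W. Nizio\l, \emph{On the $v$-Picard group of Stein spaces}, arXiv:2312.14649.

\bibitem[Fon82]{Fon} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. \textbf{65} (1982), 379--409.

\bibitem[Ier18]{Ier} E. Ieronymou, \emph{The Brauer--Manin obstruction for zero-cycles on K3 surfaces}, arXiv:1804.03908.

\bibitem[Kan87]{Kan} D. Kanevsky, \emph{Application of the conjecture on the Manin obstruction to various diophantine problems}, Ast\'erisque \textbf{147--148} (1987), 307--314.

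\bibitem[Kur98]{Kur} M. Kurihara, \emph{The exponential homomorphisms for the Milnor $K$-groups and an explicit reciprocity law}, J. Reine Angew. Math. \textbf{498} (1998), 201--221.

\bibitem[Laz65]{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[LB18]{LB} A.-C. Le Bras, \emph{Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine}, Duke Math. J. \textbf{167} (2018), 3455--3532.

\bibitem[RW25]{RW} S. Roven and A. Wang, \emph{On the Hasse principle for conic bundles over even degree extensions}, preprint, 2025.

\bibitem[Sch13a]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1; corrigendum, \textbf{4} (2016), e6.

\bibitem[Sch13b]{Sch2} P. Scholze, \emph{Perfectoid spaces: a survey}, in Current Developments in Mathematics 2012, International Press, 2013, 193--227.

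\bibitem[Sen73]{Sen} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. \textbf{97} (1973), 160--170.

\bibitem[Sko09]{Sko} A. Skorobogatov, \emph{Diagonal quartic surfaces}, Oberwolfach Report 33 (2009).

\bibitem[Tat67]{Tat} J. Tate, \emph{$p$-divisible groups}, in Proceedings of a Conference on Local Fields, Springer, 1967, 158--183.

\bibitem[Vir23]{Vir} B. Viray, \emph{Rational points on varieties and the Brauer--Manin obstruction}, arXiv:2303.17796.

\end{thebibliography}

\end{document}
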